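\documentclass{amsbook}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\di}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\frontmatter
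\title{Maslov Forms and the Topological Thom Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal genus of a locally flat surface of degree $d\ge 2$ in the complex projective plane is $\lfloor d^2/4\rfloor-1$. The upper bound is due to Lee and Wilczy\'nski, and the lower bound was known for even $d$ and for prime powers. The proof combines a formula for the Maslov form of a triple of Lagrangian subspaces, with coefficients in an algebra of quaternionic power series, with a parity argument for real algebraic curves. We also show that in other simply connected four-manifolds the minimal genus can be arbitrarily far below the minimal genus of surfaces whose complement has abelian fundamental group.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter*{Introduction}

We answer two questions about locally flat surfaces in four-manifolds. The first is the topological version of Thom's problem, which asks for the least genus of a surface of given degree in $\CP$. The second is whether the least genus in a homology class of a simply connected four-manifold is always attained by a \emph{simple} surface, that is, by one whose complement has abelian fundamental group. This turns out to be true in $\CP$ and false in general.

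A smooth surface of degree $d$ in $\CP$ has genus at least $(d-1)(d-2)/2$, by Kronheimer and Mrowka \cite{km2}. Rudolph \cite{ru} found that locally flat surfaces can do better. The known lower bounds in the locally flat category come from branched coverings. Let $N$ be a closed oriented four-manifold with $H_1(N;\Z)=0$, and let a class $x\ne0$ of divisibility $d$ be represented by a surface of genus $g$. The method of Rokhlin \cite{ro} and of Hsiang and Szczarba \cite{hs} gives
\begin{equation}\tag{$*_j$}
b_2(N)+2g\ \ge\ \Bigl|\sigma(N)-\frac{2j(d-j)}{d^2}\,x\cdot x\Bigr|
\end{equation}
for those $0\le j<d$ whose order in $\Z/d$ is a power of a prime. Lee and Wilczy\'nski \cite{lw1,lw2} proved, for $N$ simply connected and $g>0$, that a simple surface exists exactly when $(*_j)$ holds for \emph{all} $j$. For recent work on simple surfaces with boundary see \cite{pe}.

In $\CP$ the strongest inequality is the one with $j=\lfloor d/2\rfloor$. This residue has order $2$ if $d$ is even and order $d$ if $d$ is odd. Hence these results determine the minimal genus if $d$ is even or a prime power. As far as we know, the other degrees have remained open. For $d=15$ the known bounds are $53$ and $55$, and for $d=105$ they are $2699$ and $2755$. The difficulty is that the first Betti number of the branched covering need not vanish, and it enters the estimate with the unfavourable sign.

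One formula in our proof resembles Wahl's work on the noncommutative Maslov index \cite{wah}. The Maslov index of three Lagrangian subspaces is the signature of a quadratic form. By Wall \cite{wa1} this form describes intersection numbers in a four-manifold cut into three pieces, and by Cappell, Lee and Miller \cite{clm} its signature is a sum of three $\eta$-invariants, one for each pair. Wahl's idea is to take coefficients in a noncommutative algebra, so that the relation between the triple and the three pairs acquires terms of positive degree which the signature does not see. Our coefficients lie in the algebra $\HH[[u]]$. The resulting formula, Prop.~\ref{maslov}, expresses the value of the Maslov form on the obstruction to deforming a flat connection as a sum of three Chern--Simons terms. These vanish in our situation, so the obstruction is isotropic. Since the coefficients are formal, we need none of the analysis in \cite{wah}.

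On the other hand, if $(*_j)$ fails, then an abelian representation of the group of the complement has many infinitesimal deformations. A parity argument produces one whose obstruction is not isotropic. For the second question we change coefficients once more: we find a positive vector over a group $C^*$-algebra and then move it into the integral group ring.

Several ingredients have predecessors. Counting the ends of a one-dimensional space at a single reducible point is the method of Fintushel and Stern \cite{fs}. Connections with prescribed holonomy around a surface were studied in \cite{km1}, and deformations of abelian representations of knot groups in \cite{fk}. Isotropy of obstructions is familiar from sheaves on Calabi--Yau fourfolds \cite{bj,ot}. The separation argument in \S\ref{positivity} is that of Helton and McCullough \cite{hm}.

In the following $x^\perp\subset H_2(N;\R)$ is the orthogonal complement of $x$. The zero space counts as definite.

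\begin{thA}
Let $N$ be a closed oriented topological four-manifold with $H_1(N;\Z)=0$. Let $x\ne 0$ be a class of divisibility $d$ such that the intersection form is definite on $x^\perp$. If $x$ is represented by a locally flat surface of genus $g$, then $(*_j)$ holds for all $0\le j<d$.

In particular the minimal genus of a locally flat surface of degree $d\ge2$ in $\CP$ is
$$\Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor-1\ .$$
\end{thA}

\begin{thB}
Let $d>1$ be odd and not a prime power, and let $n\ge1$. There are a connected sum $N$ of copies of $\CP$ and $\CPb$ and a locally flat surface $F\subset N$, with $[F]$ of divisibility $d$, such that every simple surface in the class $[F]$ has genus at least $g(F)+n$.
\end{thB}

\section*{Summary}

Chapter 1 translates $(*_j)$ into a statement about the branched covering and describes the obstructions to deforming an abelian representation. Chapter 2 contains the formula for the Maslov form and the isotropy of the obstructions. Theorem A is proved in Chapter 3 and Theorem B in Chapter 4. Chapter 5 supplies two tools, one from real algebraic geometry and one about group rings. It does not depend on the other chapters.

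\section*{Notation and conventions}

Manifolds are topological and oriented unless stated otherwise. Surfaces in four-manifolds are closed, connected and locally flat, and the four-manifolds are connected. The divisibility of a class is the largest integer dividing it. We write $b^\pm(N)$ for the indices of inertia of the intersection form.

The quaternions are $\HH=\C\oplus\C\mathbf j$. The real part $\re:\HH\to\R$ is a trace. We set $\g=\Ker\re=\g^+\oplus\g^-$, where $\g^+=\R i$ and $\g^-=\C\mathbf j$. These are the eigenspaces of the involution $\iota(q)=iqi^{-1}$. For any vector space $V$ with an involution, $V^\pm$ are the eigenspaces, and a vector is \emph{homogeneous} if it lies in one of them. Wedge signs are omitted.

\chapter{Preliminaries}

\section{The geometric situation}\label{situation}

Let $N$ be a closed four-manifold with $H_1(N;\Z)=0$. Let $F\subset N$ be a surface of genus $g$ whose class $x\neq0$ has divisibility $d$. It has a normal disc bundle (\cite{fq}, \S 9.3). Let $X$ be the complement of the open disc bundle. Then $H_1(X;\Z)\cong\Z/d$, generated by a meridian $\mu$. Let $p:Y\to N$ be the corresponding $d$-fold covering branched along $F$.

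For $j\in\Z/d$ let $\C_j$ be the local system on which $\mu$ acts by $e^{2\pi ij/d}$. Assume $j\neq0$. Then $H^*(\partial X;\C_j)=0$, and
$$H^*_j:=H^*(X;\C_j)=H^*(X,\partial X;\C_j)$$
is an eigenspace of the deck group in $H^*(Y;\C)$. The invariant part of $H^*(Y;\R)$ is $p^*H^*(N;\R)$. The hermitian form $\langle\alpha\cup\bar\beta,[Y]\rangle$ on $H^2_j$ is nondegenerate. Let $b_j^\pm$ be its indices of inertia and let $k_j=\dim_\C H^1_j$.

The Euler characteristic of $X$ and Poincar\'e duality give
$$b_j^++b_j^--2k_j=b_2(N)+2g\ .$$
By Rokhlin's formula \cite{ro}, for $0<j<d$,
$$b_j^+-b_j^-=\sigma(N)-\frac{2j(d-j)}{d^2}\,x\cdot x\ .$$
It holds for locally flat surfaces by the topological $G$-signature theorem (\cite{wa2}, \S 14B; see \cite{lw1}). Hence
\begin{equation}\label{index}
b_j^\pm-k_j=b^\pm(N)+g\mp\frac{j(d-j)}{d^2}\,x\cdot x\ .
\end{equation}
The inequality $(*_0)$ is trivial, and for the others we obtain:

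\begin{lem}\label{reform}
Let $0<j<d$.
\begin{enumerate}
\item The inequality $(*_j)$ is equivalent to $k_j\le\min(b_j^+,b_j^-)$.
\item If $F$ is simple, or if the order of $j$ is a power of a prime $\ell$, then $k_j=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from \eqref{index}.

(2) If $F$ is simple, then $\pi_1(X)$ is finite. In the second case let $\xi=e^{2\pi ij/d}$ and suppose $k_j>0$. Then there is a nonzero cocycle $\pi_1(X)\to\Q(\xi)$ vanishing on $\mu$. Scale it so that it is integral at the prime $(1-\xi)$ and nonzero modulo this prime. Its reduction is a nonzero homomorphism $\pi_1(X)\to\Z/\ell$ vanishing on $\mu$, which is impossible.
\end{proof}

We will use the following existence theorem.

\begin{theorem}[Lee and Wilczy\'nski \cite{lw2}]\label{LW}
Let $N$ be closed and simply connected, let $x\neq0$ have divisibility $d$, and let $g>0$. Then $x$ is represented by a simple surface of genus $g$ if and only if $(*_j)$ holds for all $0\le j<d$.
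\end{theorem}

\section{Representations and obstructions}\label{reps}

For $m\ge1$ let $U_m$ be the group of units of $\HH[u]/(u^m)$ with constant term $1$. There is a central extension
$$0\to\HH\to U_{m+1}\to U_m\to1\ ,$$
whose first map is $q\mapsto1+u^mq$.

\begin{ddd}
The {\sc obstruction} of a homomorphism $\rho:G\to U_m$ is the class $o(\rho)\in H^2(G;\HH)$ of the pullback of this extension.
\end{ddd}

Now let $d$ be odd and fix $0<j<d$. Choose $\zeta\in\C$ with $\zeta^d=1$ and $\zeta^2=e^{2\pi ij/d}$. Let $\Gamma$ be the quotient of $\pi_1(X)$ by the normal closure of $\mu^d$, and define $\rho_0:\Gamma\to S^1\subset\HH^\times$ by $\rho_0(\mu)=\zeta$. The kernel of $\Gamma\to\Z/d$ is $\pi_1(Y)$. We let $\Gamma$ act on $\g$ by conjugation with $\rho_0$. Then $\g^+$ is trivial and $\g^-\cong\C_j$.

Choose a finite presentation
$$\Gamma=\F/\RR\ ,\qquad \F=\langle\mu,y_1,\dots,y_n\mid\mu^d\rangle\ ,$$
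where $\rho_0(y_\nu)=1$ for all $\nu$ and $\RR$ is the normal closure of $r_1,\dots,r_s$. Let $P=(S^3)^n\subset\HH^n$. We regard a point of $P$ as a homomorphism $\rho:\F\to S^3$ with $\rho(\mu)=\zeta$. The map
$$\Phi:P\to\HH^s\ ,\qquad\Phi(\rho)=(\rho(r_1)-1,\dots,\rho(r_s)-1)$$
is polynomial and commutes with $\iota$. Its zeros are representations of $\Gamma$. A zero fixed by $\iota$ takes values in $S^1$. Since $\mu$ generates $H_1(\Gamma)$, \emph{the only fixed zero is $\rho_0$}. Let $D:\g^n\to\HH^s$ be the derivative of $\Phi$ at $\rho_0$.

Let $\CC$ be the space of $\F$-equivariant homomorphisms $\RR\to\g$. Evaluation on $r_1,\dots,r_s$ identifies it with an $\iota$-invariant subspace of $\HH^s$. For $c\in\CC$, push the extension $\RR\to\F\to\Gamma$ out along $c$. Restrict the resulting class in $H^2(\Gamma;\g)$ to $\pi_1(Y)$ and pull it back to $Y$. This defines a linear map
$$o:\CC\to H^2(Y;\g)$$
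with $o(\CC^+)\subset p^*H^2(N;\R)\,i$ and $o(\CC^-)\subset H^2_j\,\mathbf j$.

\begin{lem}\label{linear}
\begin{enumerate}
\item The map $D$ is injective on $(\g^+)^n$. Its real rank on $(\g^-)^n$ is $2n-2k_j$.
\item $\Ker o=\Ran D$.
\end{enumerate}
\end{lem}

\begin{proof}
A vector $v\in\g^n$ determines a cocycle $z:\F\to\g$ with $z(\mu)=0$ and $z(y_\nu)=v_\nu$, and $Dv=z|_\RR$.

(1) The kernel of $D$ consists of the cocycles of $\Gamma$ vanishing on $\mu$. With values in $\g^+$ there are none except $0$. With values in $\g^-$ there is exactly one in each class of $H^1_j$, since $\zeta^2\neq1$.

(2) The five-term sequence
$$H^1(\F;\g)\to\CC\to H^2(\Gamma;\g)$$
is exact. Every class in $H^1(\F;\g)$ contains a cocycle vanishing on $\mu$, because $\mu$ has finite order. Hence the range of the first map is $\Ran D$. Restriction to the finite index subgroup $\pi_1(Y)$ is injective, and so is $H^2(\pi_1(Y);\g)\to H^2(Y;\g)$.
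\end{proof}

\begin{lem}\label{arc}
Let $\gamma$ be an analytic arc in $P$ with $\gamma(0)=\rho_0$ and
$$\Phi(\gamma(u))=u^mc+O(u^{m+1})\ ,\qquad m\ge1\ .$$
\begin{enumerate}
\item We have $c\in\CC$, and $o(c)$ is the pullback to $Y$ of the obstruction of a homomorphism $\pi_1(Y)\to U_m$.
\item The class $o(c)$ vanishes on the surface $\tilde F=p^{-1}(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Taylor series of $\gamma$ is a homomorphism $\rho:\F\to\HH[[u]]^\times$ with values of norm one and with constant term $\rho_0$. It maps $\RR$ into the normal subgroup $1+u^m\HH[[u]]$. On $\RR$ the coefficient of $u^m$ is an equivariant homomorphism to $\g$, which equals $c$. Modulo $u^m$ the homomorphism $\rho$ descends to $\Gamma$ and maps $\pi_1(Y)$ to $U_m$. Modulo $u^{m+1}$ it maps the pushout extension, restricted to $\pi_1(Y)$, to the extension $U_{m+1}\to U_m$.

(2) The meridian is central in $\pi_1(\partial X)$. Hence, for a suitable base point, the image of $\pi_1(\tilde F)$ in $\Gamma$ commutes with $\mu$. Since $\rho(\mu)=\zeta$ is not real, $\rho$ maps this image into the commutative ring $\C[u]/(u^m)$. The relation of a surface group is a product of commutators. Thus any lifts of the standard generators to $\C[u]/(u^{m+1})$ define a lift of $\pi_1(\tilde F)\to U_m$ to $U_{m+1}$.
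\end{proof}

\chapter{The Maslov Form and the Obstruction}

\section{The Maslov form of a four-manifold}

Let $M$ be a closed connected smooth four-manifold. By Gay and Kirby \cite{gk} it has a trisection $M=M_0\cup M_1\cup M_2$. This means that each $M_\nu$, $\nu\in\Z/3$, is a four-dimensional $1$-handlebody, that the sets $B_\nu=M_\nu\cap M_{\nu+1}$ are three-dimensional handlebodies with common boundary $\Sigma=M_0\cap M_1\cap M_2$, and that $\partial M_\nu=B_\nu\cup B_{\nu-1}$. We choose orientations such that
$$\partial M_\nu=B_\nu-B_{\nu-1}\ ,\qquad\partial B_\nu=\Sigma\ .$$
For $1$-forms with values in $\HH$ or in $\HH[[u]]$ set
$$\omega(\alpha,\beta)=\int_\Sigma\re(\alpha\beta)\ .$$
This pairing is skew, so
\begin{equation}\label{triangle}
\sum_{\nu\in\Z/3}\omega(\alpha_\nu,\alpha_{\nu+1})=\omega(\alpha_1-\alpha_0,\alpha_2-\alpha_1)\ .
\end{equation}
It makes $H^1(\Sigma;\HH)$ a symplectic vector space, in which the images $L_\nu$ of $H^1(B_\nu;\HH)$ are Lagrangian.

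\begin{ddd}
The {\sc Maslov form} of $(L_0,L_1,L_2)$ is the quadratic form $q(v)=\omega(v_0,v_1)$ on the space of $v\in L_0\oplus L_1\oplus L_2$ with $v_0+v_1+v_2=0$.
\end{ddd}

Let $\phi$ be a closed $\HH$-valued $2$-form on $M$. Since $H^2(M_\nu;\R)=0$, there are $1$-forms $b_\nu$ on $M_\nu$ with $\di b_\nu=-\phi$. The forms $b_{\nu+1}-b_\nu$ on $B_\nu$ are closed. They define classes $v_\nu\in L_\nu$ with sum zero. The following is Wall's description of the intersection form \cite{wa1}.

\begin{lem}\label{wall}
$\int_M\re(\phi^2)=-q(v)$.
\end{lem}

\begin{proof}
On $M_\nu$ we have $\phi^2=-\di(b_\nu\phi)$, and on $B_\nu$ we have $\di\re(b_\nu b_{\nu+1})=\re((b_\nu-b_{\nu+1})\phi)$. Two applications of Stokes' theorem give
$$\int_M\re(\phi^2)=-\sum_\nu\int_{B_\nu}\re((b_\nu-b_{\nu+1})\phi)=-\sum_\nu\omega(b_\nu,b_{\nu+1})\ .$$
Now use \eqref{triangle}.
\end{proof}

\section{The formula for a triple}

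By a \emph{connection} we mean a series $a=\sum_{k\ge1}u^ka^{(k)}$ of $\HH$-valued $1$-forms. Its curvature is $R(a)=\di a+a^2$. Let $a$ be a connection on $M$ with
$$R(a)=u^m\phi+O(u^{m+1})\ ,\qquad m\ge1\ .$$
The Bianchi identity $\di R=Ra-aR$ shows that $\phi$ is closed. With $b_\nu$ as above, $a+u^mb_\nu$ is flat modulo $u^{m+1}$ on $M_\nu$. Repeating this step we obtain flat connections
$$a_\nu=a+u^mb_\nu+O(u^{m+1})$$
on $M_\nu$. To the pair $(B_{\nu-1},B_\nu)$ we associate the Chern--Simons invariant
$$\eta_\nu=-\frac13\int_{B_\nu-B_{\nu-1}}\re(a_\nu^3)\ \in\R[[u]]\ .$$
These series play the role of the $\eta$-forms of \cite{wah}.

\begin{prop}\label{maslov}
$$u^{2m}q(v)\equiv\eta_0+\eta_1+\eta_2\pmod{u^{2m+1}}\ .$$
\end{prop}

\begin{proof}
If $\alpha,\beta$ are flat, then $\di(\alpha\beta)=\alpha\beta^2-\alpha^2\beta$. By the trace property it follows that
$$\re(\beta^3-\alpha^3)=\re\bigl((\beta-\alpha)^3\bigr)+3\,\di\re(\alpha\beta)\ .$$
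On $B_\nu$ we have $a_{\nu+1}-a_\nu=u^m(b_{\nu+1}-b_\nu)+O(u^{m+1})$. Hence
$$\sum_\nu\eta_\nu=\frac13\sum_\nu\int_{B_\nu}\re(a_{\nu+1}^3-a_\nu^3)=\sum_\nu\omega(a_\nu,a_{\nu+1})+O(u^{3m})\ .$$
By \eqref{triangle} the last sum is $u^{2m}q(v)+O(u^{2m+1})$.
\end{proof}

\begin{cor}\label{isotropic}
For any group $G$ and any homomorphism $\rho:G\to U_m$,
$$\re\bigl(o(\rho)\cup o(\rho)\bigr)=0\ \in H^4(G;\R)\ .$$
\end{cor}

\begin{proof}
By Thom's theorem $H_4(G;\Q)$ is spanned by the classes of closed smooth four-manifolds $M\to BG$. Thus it suffices to evaluate on such an $M$.

Since $U_m$ is a contractible Lie group, the flat bundle on $M$ defined by $\rho$ is smoothly trivial. Hence it is given by a connection $a$ with $R(a)=u^m\phi+O(u^{m+1})$. Triangulate $M$. Parallel transport along the edges, taken modulo $u^{m+1}$, lifts the $U_m$-valued cocycle of the flat bundle to $U_{m+1}$. Modulo $u^{m+1}$ the curvature is central, so the holonomy around a triangle $\Delta$ is $1-u^m\int_\Delta\phi$. Therefore $\phi$ represents the pullback of $o(\rho)$, up to sign.

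For flat $\alpha$ we have $\di\re(\alpha^3)=-\re(\alpha^4)=0$, since a cyclic permutation of four $1$-forms changes the sign of the trace. By Stokes' theorem on $M_\nu$ each $\eta_\nu$ vanishes. Now Prop.~\ref{maslov} and Lemma \ref{wall} give $\int_M\re(\phi^2)=0$.
\end{proof}

The last step can also be read off from the coefficient of $u^{2m}$ in the Chern--Weil identity $\int_M\re(R(a)^2)=0$. Prop.~\ref{maslov} is the form this identity takes when $M$ is cut into three pieces.

\chapter{The Genus Inequality}

\section{The estimate for the first Betti number}

We return to the situation of \S\ref{situation}.

\begin{theorem}\label{main}
Assume that $d$ is odd and that $x^\perp$ is definite. Then $k_j\le\min(b_j^+,b_j^-)$ for all $0<j<d$.
\end{theorem}

\begin{proof}
We use the notation of \S\ref{reps}. Let $b=\min(b_j^+,b_j^-)$ and suppose that $k_j>b$. Then $n\ge1$. Consider the quadratic form
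$$Q(c)=-\bigl\langle\re(o(c)\cup o(c)),[Y]\bigr\rangle$$
on $\CC$. If $o(c)=(p^*\xi)\,i$, then $Q(c)=d\,\langle\xi\cup\xi,[N]\rangle$. If $o(c)=\alpha\mathbf j$, then $Q(c)=\langle\alpha\cup\bar\alpha,[Y]\rangle$.

The space $H^2_j$ has a definite subspace of real codimension $2b$. Its preimage in $\CC^-$ has codimension at most $2b$ and contains $(\Ran D)^-$. Let $S$ be a complement of $(\Ran D)^-$ in this preimage. By Lemma \ref{linear} the form $Q$ is definite on $S$, and the codimension of $S$ in $\CC^-$ is at most
$$2b+2n-2k_j\le2n-2\ .$$
Let $V$ be a space with an involution such that $\dim V^+=n$ and $\dim V^-=2n-1$. By this estimate and Lemma \ref{linear} (1) there is an equivariant linear map $\Lambda:\HH^s\to V$ such that
\begin{itemize}
\item[(i)] $\Lambda D:(\g^+)^n\to V^+$ is bijective,
\item[(ii)] $\Ker\Lambda\cap\CC^-=S$.
\end{itemize}
Since $\rho_0$ is the only fixed zero of $\Phi$, Prop.~\ref{parity} applies. It yields an analytic arc $\gamma$ through $\rho_0$ with
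$$\Phi(\gamma(u))=u^mc+O(u^{m+1})\ ,$$
where $c$ is nonzero and homogeneous and $\Lambda c=0$. By Lemma \ref{arc} (1) and Cor.~\ref{isotropic}, applied to $G=\pi_1(Y)$, we have $c\in\CC$ and $Q(c)=0$.

If $c\in\CC^-$, then $c\in S$ by (ii). This is impossible because $Q$ is definite on $S$.

If $c\in\CC^+$, write $o(c)=(p^*\xi)\,i$. By Lemma \ref{arc} (2) the Poincar\'e dual of $\xi$ lies in $x^\perp$. Its square vanishes, so $\xi=0$. By Lemma \ref{linear} (2) it follows that $c\in D((\g^+)^n)$. Now (i) gives $c=0$, which is again a contradiction.
\end{proof}

\section{The minimal genus}

\begin{proof}[Proof of Theorem A]
For odd $d$ the inequalities follow from Theorem \ref{main} and Lemma \ref{reform}. For even $d$ the inequalities $(*_0)$ and $(*_{d/2})$ hold by Lemma \ref{reform}. They imply the others, since $0\le j(d-j)\le d^2/4$.

For a class of degree $d\ge2$ in $\CP$ we have $x^\perp=0$ and $x\cdot x=d^2$. Taken together, the inequalities $(*_j)$ say that $g\ge\lfloor d^2/4\rfloor-1$. This value is attained by a conic if $d=2$, and by Theorem \ref{LW} if $d\ge3$.
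\end{proof}

\begin{cor}
Let $N$ be closed and simply connected and let $x\ne0$ have divisibility $d$. Assume that $N$ is definite, or that $b_2(N)\le2$, or that $b^+(N)=1$ and $x\cdot x\ge0$. For $g>0$ the following are equivalent:
\begin{enumerate}
\item $x$ is represented by a locally flat surface of genus $g$,
\item $x$ is represented by a simple surface of genus $g$,
\item $(*_j)$ holds for all $0\le j<d$.
\end{enumerate}
\end{cor}

\begin{proof}
If $x\cdot x=0$, then (3) always holds. Otherwise $x^\perp$ is definite, and (1) implies (3) by Theorem A. By Theorem \ref{LW}, (3) implies (2).
\end{proof}

For example, let $(a,b)$ be a class in $S^2\times S^2$ with $ab\ne0$ and $d=\gcd(a,b)\ge2$. Its minimal genus is $2\lfloor d^2/4\rfloor\,|ab|/d^2-1$.

\chapter{Surfaces below the Simple Bound}

In this chapter $d>1$ is odd and not a prime power, and $l=(d-1)/2$. For a surface $F\subset N$ of genus $g$ and class $x$ set
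$$\delta(N,F)=b^+(N)+g-\frac{l(d-l)}{d^2}\,x\cdot x\ .$$
This number is additive under connected sums of pairs. If $H_1(N;\Z)=0$ and $x$ has divisibility $d$, then $\delta=b_l^+-k_l$ by \eqref{index}. So $\delta\ge0$ if in addition $F$ is simple. We construct a pair with $\delta=-1$.

\section{Admissible pairs}

Let $A=\Z[e^{2\pi i/d}]$. Let the generator $t$ of the cyclic group $C$ of order $d$ act on $A$ by multiplication with $e^{2\pi i/d}$, and set
$$\pi=A\rtimes C\ .$$
As $d$ is odd and not a prime power, $1-t$ and $1-t^2$ are automorphisms of $A$. Hence $t$ normally generates $\pi$, and $H_1(\pi)=\Z/d$. The group $\pi$ is virtually abelian and has no elements of order two. Let $\ve_j$ be the character of $\pi$ with $\ve_j(t)=e^{2\pi ij/d}$.

The algebra $H^*(A;\C)$ is the exterior algebra on eigenvectors $e_\alpha$ of $t$, indexed by $\alpha\in(\Z/d)^\times$, with $\bar e_\alpha=e_{-\alpha}$. The subspace $H^*(\pi;\C_j)$ is spanned by the monomials whose indices have sum $j$. In particular $\dim H^1(\pi;\C_l)=1$.

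\begin{lem}\label{fourform}
There is $z\in H_4(A;\Z)$ such that the hermitian form $\langle\xi\cup\bar\xi',z\rangle$ on $H^2(\pi;\C_l)$ is negative definite.
\end{lem}

\begin{proof}
A basis of $H^2(\pi;\C_l)$ is given by the products $e_\alpha e_\beta$, where $\{\alpha,\beta\}$ runs through the two-element sets of units with sum $l$. For such a set the four residues $\pm\alpha,\pm\beta$ are distinct, and $\{\alpha,\beta\}$ is the only pair among them with sum $l$.

Define a functional on $H^4(A;\C)$ by the value $-1$ on these monomials $e_\alpha e_\beta\bar e_\alpha\bar e_\beta$ and the value $0$ on all other basis monomials. It is real, and the Gram matrix of the associated hermitian form is minus the identity. Approximate it by a rational class and take a positive multiple.
\end{proof}

We fix $z$ and regard it also as an element of $H_4(\pi;\Q)=H_4(B\pi,BC;\Q)$.

\begin{ddd}
A pair $(N,F)$ with exterior $X$ is {\sc admissible} if $N$ is closed with vanishing Kirby--Siebenmann invariant and there is a map $f:(X,\partial X)\to(B\pi,BC)$ such that $f_*:\pi_1(X)\to\pi$ is an isomorphism, $f_*\mu=t$ and $f_*[X]=z$.
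\end{ddd}

For an admissible pair $N$ is simply connected, $[F]$ has divisibility $d$, and $k_l=1$. Thus $\delta=b_l^+-1$.

By Theorem \ref{LW} there is a simple surface $F_d\subset\CP$ of degree $d$ and genus $l(d-l)-1$. It satisfies $\delta(\CP,F_d)=0$.

\begin{lem}\label{exist}
Admissible pairs exist.
\end{lem}

\begin{proof}
Represent $z\in\bigwedge^4A$ by a map $M\to BA$, where $M$ is a connected sum of four-tori and copies of $S^1\times S^3$. We may assume that the map is surjective on fundamental groups. The exterior of $F_d$ in $\CP\#M$ has fundamental group $C*\pi_1(M)$. It maps to $(B\pi,BC)$, surjectively on $\pi_1$, and represents $z$. Since $\pi$ is finitely presented, finitely many surgeries on circles in the interior kill the kernel. They change neither the homology class nor the Kirby--Siebenmann invariant.
\end{proof}

Let $(N_1,F_1)$ be the connected sum of two copies of $(\CP,F_d)$, with exterior $X_1$. Then $\pi_1(X_1)=C$ and $\delta(N_1,F_1)=0$. In a connected sum of pairs the exteriors are glued along a solid torus whose core is the meridian. Hence a connected sum with $(N_1,F_1)$ preserves admissibility and $\delta$. The same holds for a connected sum with $\CPb$ away from the surface.

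\section{Removing a positive direction}

We write $\lambda$ for the equivariant intersection form on $\pi_2$, with the convention $\lambda(vs,vs)=s^*\lambda(v,v)s$. If $\pi_1(X)=\pi$ or $C$, then the image of $v\in\pi_2(X)$ in $H_2(X;\C_j)$ has square $\ve_j(\lambda(v,v))$.

Suppose that the complex span of these images contains a vector of positive square. Then there is $v\in\pi_2(X)$ with $\ve_j(\lambda(v,v))>0$. For $j\neq0$ this follows by approximation and clearing denominators, since $\Q(e^{2\pi ij/d})$ is dense in $\C$. For $j=0$ the form is defined over $\Q$.

\begin{lem}\label{vectors}
\begin{enumerate}
\item For $j\ne\pm l$ there is $w_j\in\pi_2(X_1)$ such that $\nu_j=\lambda(w_j,w_j)\in\Z C$ satisfies $\ve_j(\nu_j)>0$.
\item If $(N,F)$ is admissible and $\delta(N,F)\ge0$, then there is $v\in\pi_2(X)$ such that $c=\lambda(v,v)\in\Z\pi$ satisfies $\ve_{\pm l}(c)>0$.
\item In every unitary representation of $\pi$ in which all $\nu_j$ are negative semidefinite, $c$ acts as a positive scalar.
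\end{enumerate}
\end{lem}

\begin{proof}
We use the exact Hopf sequence
$$\pi_2(X)\otimes_{\Z\pi_1(X)}\C_j\to H_2(X;\C_j)\to H_2(\pi_1(X);\C_j)\to0\ .$$

(1) For $X_1$ the last group vanishes. For $j\neq0,\pm l$, equation \eqref{index} gives $b_j^+=2l(d-l)-2j(d-j)>0$. For $j=0$, the class $(1,-1)\in H_2(N_1)$ has positive square. It is orthogonal to $[F_1]=(d,d)$ and therefore comes from $X_1$.

(2) Under Poincar\'e duality the span of the spherical classes is the orthogonal complement of $f^*H^2(\pi;\C_l)$ in $H^2_l$. The latter subspace is negative definite by Lemma \ref{fourform} and $f_*[X]=z$. Hence its complement has positive index $b_l^+=\delta+1>0$. Finally $\ve_{-l}(c)=\ve_l(c)$, because $c$ is selfadjoint with real coefficients.

(3) By (1) the only possible eigenvalues of $t$ are $e^{\pm2\pi il/d}$. So $t$ satisfies a quadratic equation. Suppose that the spectral measure of $A$ has a character $\chi\ne1$ in its support. The characters $\chi,t\chi,t^2\chi$ are distinct, since $1-t$ and $1-t^2$ are automorphisms of $A$. If $\xi\neq0$ is a vector with spectral support in a small neighbourhood of $\chi$, then $\xi,t\xi,t^2\xi$ are pairwise orthogonal. This contradicts the quadratic equation. Hence $A$ acts trivially, and the representation is a sum of copies of $\ve_{\pm l}$.
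\end{proof}

We need the sphere embedding theorem (\cite{fq}, \S 5.1; \cite{prt}) in the following form. Let $X$ be a four-manifold with virtually abelian fundamental group. Let $S,S'$ be framed immersed spheres in its interior with vanishing self-intersection invariants and $\lambda(S,S')=1$. Then $S$ is homotopic to a locally flat embedded sphere with trivial normal bundle which has a geometrically dual immersed sphere.

\begin{prop}\label{reduce}
If there is an admissible pair with $\delta\ge0$, then there is one whose value of $\delta$ is smaller by one.
\end{prop}

\begin{proof}
Let $(N,F)$ be the given pair. By Lemma \ref{vectors} and Prop.~\ref{positiv} there are $a\in\Z$ and finite families $s_\alpha,r_\beta\in\Z\pi$ with
$$a^2c+\sum_\alpha s_\alpha^*\nu_{j(\alpha)}s_\alpha-\sum_\beta r_\beta^*r_\beta=1\ .$$
Form the connected sum of $(N,F)$ with one copy of $(N_1,F_1)$ for each $\alpha$, with one copy of $\CPb$ for each $\beta$, and with two further copies of $\CPb$. The resulting pair $(N',F')$ is admissible and has the same $\delta$. Let $X'$ be its exterior.

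Let $w_\alpha$ be the class $w_{j(\alpha)}$ in the $\alpha$-th copy of $X_1$. Let $E_\beta,E,E'$ be the spheres of square $-1$ in the copies of $\CPb$. Spheres in different summands are disjoint. Hence
$$v'=va+\sum_\alpha w_\alpha s_\alpha+\sum_\beta E_\beta r_\beta\ \in\pi_2(X')$$
satisfies $\lambda(v',v')=1$. The classes $S=v'+E$ and $S'=v'+E'$ have
$$\lambda(S,S)=\lambda(S',S')=0\ ,\qquad\lambda(S,S')=1\ .$$
Since $\pi$ has no elements of order two, they are represented by framed immersions with vanishing self-intersection invariants. Embed $S$ by the sphere embedding theorem and perform surgery on it.

Because of the dual sphere the fundamental group of the exterior does not change. The map to $B\pi$ extends over the trace of the surgery, so the new pair is admissible. The genus and the normal Euler number of the surface stay the same, and so does the signature of the ambient manifold. Its Euler characteristic drops by two. Hence $b^+$ drops by one, and so does $\delta$.
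\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{exist} and Prop.~\ref{reduce} there is an admissible pair with $\delta=-1$. Let $(N,F)$ be the connected sum of $n$ copies of it and one copy of $\CPb$. Then $[F]$ has divisibility $d$ and $\delta(N,F)=-n$. A simple surface in the same class has $\delta\ge0$, so its genus is at least $g(F)+n$.

Since $\delta<0$, the class $[F]$ has positive square. Hence the intersection form of $N$ is odd and indefinite. Moreover $N$ is simply connected with vanishing Kirby--Siebenmann invariant. By Freedman's classification (\cite{fq}, \S 10.1) it is homeomorphic to a connected sum of copies of $\CP$ and $\CPb$.
\end{proof}

\chapter{Techniques}

\section{Real algebraic curves with an involution}

Let $E,W,V$ be finite dimensional euclidean spaces with orthogonal involutions, all denoted by $\iota$. Let $P\subset E$ be an invariant real algebraic set which is a compact connected smooth submanifold. Let $\Phi:P\to W$ be an equivariant polynomial map.

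We use the following facts. The Zariski closure of a semialgebraic set has the same dimension as the set, and a compact semialgebraic set of dimension at most one is a finite graph \cite{bcr}. Near a non-isolated point, a real algebraic set of dimension one is a finite union of injective analytic arcs passing through the point and meeting only there (\cite{mi}, Lemma 3.3). Each arc consists of two \emph{half-branches}, so the number of half-branches at any point is even.

\begin{prop}\label{parity}
Assume that $Z=\Phi^{-1}(0)$ contains exactly one fixed point $p$ of $\iota$. Let $T=T_pP$ and assume that $\dim V^-=\dim T^--1$. Let $\Lambda:W\to V$ be an equivariant linear map such that $\Lambda\circ\di\Phi_p:T^+\to V^+$ is bijective.

Then there is an analytic arc $\gamma$ in $P$ with $\gamma(0)=p$ and
$$\Phi(\gamma(u))=u^mc+O(u^{m+1})\ ,$$
where $m\ge1$, the vector $c\in W$ is nonzero and homogeneous, and $\Lambda c=0$.
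\end{prop}

\begin{proof}
We first construct a curve. Consider the affine space of equivariant polynomial maps $L:E\to\Hom(W,V)$ of degree at most two with $L(p)=\Lambda$. Let $P'$ be the open set of points of $P\setminus Z$ which are not fixed. For $y\in P'$ the points $p,y,\iota y$ are distinct. By interpolation and averaging, $L(y)$ can be prescribed arbitrarily. Hence $L\mapsto L(y)\Phi(y)$ maps onto $V$. By Sard's theorem we can fix $L$ such that $0$ is a regular value on $P'$ of the equivariant map
$$f:P\to V\ ,\qquad f(y)=L(y)\Phi(y)\ .$$
Since $\dim V=\dim P-1$, the set $C'=f^{-1}(0)\cap P'$ is a semialgebraic $1$-manifold. Its Zariski closure $C$ is invariant, has dimension at most one and lies in $f^{-1}(0)$. No irreducible component of $C$ lies in $Z$, so $C\cap Z$ is finite.

Since $\di f_p=\Lambda\circ\di\Phi_p$, the point $p$ is isolated among the fixed zeros of $f$. The other fixed zeros form a compact set disjoint from $Z$. Hence for small $\ve>0$ the set
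$$K=\{y\in P\mid|\Phi(y)|^2\le\ve\}$$
contains no fixed zero of $f$ except $p$. We choose $\ve$ to be a regular value of $|\Phi|^2$ on $P$ and on $C'$. Then $K$ is a compact manifold with boundary. The zeros of $f$ on $\partial K$ form the finite set $C\cap\partial K$, and they are transverse.

Next we show that
\begin{equation}\label{modfour}
\#(C\cap\partial K)\equiv2\pmod4\ .
\end{equation}
There are equivariant coordinates $(y^+,y^-)\in V^+\oplus T^-$ near $p$ in which the component $f^+$ of $f$ equals $y^+$. Using an invariant cut-off function, replace $f^-$ near $p$ by a surjective linear function of $y^-$. This creates no new fixed zeros. The modified map is transverse to $0$ near $p$ and near $\partial K$. Its other zeros in $K$ lie where $\iota$ acts freely, so a small equivariant perturbation makes it transverse there too. The zero set in $K$ is now a compact $1$-manifold with boundary $C\cap\partial K$. The involution has the single fixed point $p$ on it and is a reflection near $p$. The quotient is a compact $1$-manifold whose boundary consists of $p$ and the orbits in $C\cap\partial K$. Thus the number of these orbits is odd, which proves \eqref{modfour}.

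We return to the original $f$. Remove from $C\cap K$ a small open ball centred at $p$. What remains is a finite graph with a free involution. Its points of odd valence are the points of $C\cap\partial K$ and one point for each half-branch of $C$ at $p$. The quotient graph has an even number of points of odd valence. By \eqref{modfour} the number of half-branches at $p$ is therefore congruent to $2$ modulo $4$.

Let $\gamma$ be one of the analytic arcs of $C$ through $p$. Since $C\cap Z$ is finite, $\Phi(\gamma(u))=u^mc+O(u^{m+1})$ with $m\ge1$ and $c\ne0$. From $f\circ\gamma=0$ we get $\Lambda c=0$. Along both half-branches of $\gamma$ the line $\R\Phi$ converges to $\R c$. So every line in $W$ is the limit for an even number of half-branches. By equivariance this number is the same for a line and for its image under $\iota$. If none of the limit lines were invariant, the number of half-branches would be divisible by $4$. Hence $\iota c=\pm c$ for one of the arcs.
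\end{proof}

\section{Positivity in group rings}\label{positivity}

Let $G$ be a group without elements of order two. We give $\R G$ the involution $h^*=h^{-1}$, $h\in G$, and the $l^1$-norm.

\begin{prop}\label{positiv}
Let $c$ and finitely many $\nu_j$ be selfadjoint elements of $\Z G$. Assume that $\langle\xi,c\xi\rangle>0$ for every nonzero vector $\xi$ of every unitary representation in which all $\nu_j$ are negative semidefinite. Then there are $a\in\Z$ and finite families $s_\alpha,r_\beta\in\Z G$ such that
$$a^2c+\sum_\alpha s_\alpha^*\nu_{j(\alpha)}s_\alpha-\sum_\beta r_\beta^*r_\beta=1\ .$$
\end{prop}

\begin{proof}
Let $y=\sum y_hh\in\R G$ be selfadjoint with $y_1\ge\sum_{h\ne1}|y_h|$. Summing over the pairs $\{h,h^{-1}\}$ with $h\neq1$ and choosing the signs according to $y_h$, we have
\begin{equation}\label{squares}
y=\Bigl(y_1-\sum_{h\ne1}|y_h|\Bigr)+\sum_{\{h,h^{-1}\}}|y_h|\,(1\pm h)^*(1\pm h)\ .
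\end{equation}
Hence $y$ is a sum of elements $r^*r$ with $r\in\R G$. If $y\in\Z G$, we can take $r\in\Z G$.

In the selfadjoint part of $\R G$ let $\mathcal K$ be the convex cone generated by $c$ and the elements $s^*\nu_js$ and $-r^*r$, with $r,s\in\R G$. By \eqref{squares}, $-1$ is an interior point of $\mathcal K$. Suppose that $1\notin\mathcal K$. By the Hahn--Banach theorem there is a functional $\psi$ with $\psi\le0$ on $\mathcal K$ and $\psi(1)>0$. Extend it by zero on the skewadjoint part. Then $\psi(r^*r)\ge0$ for all $r$. The GNS construction gives an orthogonal representation with a cyclic vector $\xi\neq0$ such that $\psi(y)=\langle\xi,y\xi\rangle$. In this representation, and hence in its complexification, all $\nu_j$ are negative semidefinite. Since $\psi(c)\le0$, this contradicts the assumption.

Thus $1\in\mathcal K$, and the asserted equation has a solution with real coefficients. Approximate it by rational coefficients, with a common denominator $q$ and an error of norm less than one. After multiplication by $q^2$ we obtain an element
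$$y=a^2c+\sum_\alpha s_\alpha^*\nu_{j(\alpha)}s_\alpha-\sum_\beta r_\beta^*r_\beta$$
with $a\in\Z$, $s_\alpha,r_\beta\in\Z G$ and $\|y-q^2\|\le q^2-1$. By \eqref{squares}, $y-1$ is a sum of elements $r^*r$ with $r\in\Z G$. Adding these to the family $r_\beta$ proves the assertion.
\end{proof}

\backmatter
\begin{thebibliography}{LW2}

\bibitem[BCR]{bcr} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[BJ]{bj} D.~Borisov and D.~Joyce, Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds, \emph{Geom. Topol.} 21 (2017).

\bibitem[CLM]{clm} S.~Cappell, R.~Lee and E.~Miller, On the Maslov index, \emph{Comm. Pure Appl. Math.} 47 (1994).

\bibitem[FS]{fs} R.~Fintushel and R.~Stern, Pseudofree orbifolds, \emph{Ann. of Math.} 122 (1985).

\bibitem[FQ]{fq} M.~Freedman and F.~Quinn, \emph{Topology of 4-Manifolds}, Princeton University Press, 1990.

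\bibitem[FK]{fk} C.~Frohman and E.~Klassen, Deforming representations of knot groups in $SU(2)$, \emph{Comment. Math. Helv.} 66 (1991).

\bibitem[GK]{gk} D.~Gay and R.~Kirby, Trisecting 4-manifolds, \emph{Geom. Topol.} 20 (2016).

\bibitem[HM]{hm} J.~W.~Helton and S.~McCullough, A Positivstellensatz for non-commutative polynomials, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem[HS]{hs} W.-C.~Hsiang and R.~Szczarba, On embedding surfaces in four-manifolds, \emph{Proc. Sympos. Pure Math.} 22 (1971).

\bibitem[KM1]{km1} P.~Kronheimer and T.~Mrowka, Gauge theory for embedded surfaces, I, \emph{Topology} 32 (1993).

\bibitem[KM2]{km2} P.~Kronheimer and T.~Mrowka, The genus of embedded surfaces in the projective plane, \emph{Math. Res. Lett.} 1 (1994).

\bibitem[LW1]{lw1} R.~Lee and D.~Wilczy\'nski, Locally flat 2-spheres in simply connected 4-manifolds, \emph{Comment. Math. Helv.} 65 (1990).

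\bibitem[LW2]{lw2} R.~Lee and D.~Wilczy\'nski, Representing homology classes by locally flat surfaces of minimum genus, \emph{Amer. J. Math.} 119 (1997).

\bibitem[Mi]{mi} J.~Milnor, \emph{Singular Points of Complex Hypersurfaces}, Princeton University Press, 1968.

\bibitem[OT]{ot} J.~Oh and R.~Thomas, Counting sheaves on Calabi--Yau 4-folds, I, \emph{Duke Math. J.} 172 (2023).

\bibitem[Pe]{pe} M.~Pencovitch, Simple slice surfaces, arXiv:2609.22924.

\bibitem[PRT]{prt} M.~Powell, A.~Ray and P.~Teichner, The 4-dimensional disc embedding theorem and dual spheres, arXiv:2006.05209.

\bibitem[Ro]{ro} V.~Rokhlin, Two-dimensional submanifolds of four-dimensional manifolds, \emph{Funct. Anal. Appl.} 5 (1971).

\bibitem[Ru]{ru} L.~Rudolph, Some topologically locally-flat surfaces in the complex projective plane, \emph{Comment. Math. Helv.} 59 (1984).

\bibitem[Wah]{wah} C.~Wahl, Noncommutative Maslov index and eta-forms, \emph{Mem. Amer. Math. Soc.} 189 (2007), arXiv:math/0309323.

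\bibitem[Wa1]{wa1} C.~T.~C.~Wall, Non-additivity of the signature, \emph{Invent. Math.} 7 (1969).

\bibitem[Wa2]{wa2} C.~T.~C.~Wall, \emph{Surgery on Compact Manifolds}, second edition, American Mathematical Society, 1999.

\end{thebibliography}
\end{document}
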